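\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}\def\PP{\mathbb P}
\def\qi{\mathbf i}\def\qj{\mathbf j}\def\qk{\mathbf k}
\def\cG{\mathcal G}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cN{\mathcal N}\def\cH{\mathcal H}\def\cT{\mathcal T}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Sym}{Sym}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\title{Rankin--Cohen Brackets and Non-Vanishing\\ of Triple Product $L$-Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit two elliptic curves, with newforms $f$ and $g$, such that the central value $L(\frac12,f\times g\times h)$ is non-zero for every newform $h$ of level $6$ and weight divisible by $4$ with prescribed Atkin--Lehner signs. For an arbitrary pair of newforms of squarefree level $6N$ we show that the corresponding family contains only a bounded number of vanishing central values in each weight. Both results follow from a study of the Hecke module generated by a Rankin--Cohen bracket on the $3$-adic upper half plane.
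\end{abstract}

\section{Introduction and results}

In a family of self-dual $L$-functions with root number $+1$ the central value is expected to vanish only rarely. For modular forms of growing weight, W.\ Kohnen and D.\ Zagier related this question to the span of certain Rankin--Cohen brackets \cite{KZ}. We consider it for the $L$-functions $L(s,f\times g\times h)$ of degree $8$, where $f$ and $g$ are fixed newforms and $h$ runs through newforms of fixed level and weight $k$. The size of such a family is of order $k$, while the analytic conductor is of order $k^8$.

Our first result is a family of this kind in which no central value vanishes. We write $a_n(h)$ for the Fourier coefficients of $h$ and normalise $L$-functions to have centre $\frac12$.

\begin{thm}\label{complete}
Let $f=q-q^2+q^3+\cdots$ and $g=q+q^2-q^3+\cdots$ be the newforms of the elliptic curves $66a$ and $66b$. Then
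$$L(\tfrac12,f\times g\times h)\ne0$$
for every newform $h$ on $\Gamma_0(6)$ whose weight is divisible by $4$ and which satisfies $a_2(h)<0$ and $a_3(h)<0$.
\end{thm}

This is an instance of a criterion for forms of weight $2$, which reduces non-vanishing in infinitely many weights to one computation modulo $3$ (Proposition \ref{criterion}).

For general pairs we can bound the number of exceptions. Let $N\ge1$ be squarefree and prime to $6$, and let $f$ and $g$ be newforms on $\Gamma_0(6N)$ of even weights $a\le b$. For $p=2,3$ let $\epsilon_p(f)$ be the sign of $a_p(f)$. Denote by $\cH_k(f,g)$ the set of newforms $h$ of weight $k$ on $\Gamma_0(6)$ with
$$\epsilon_p(h)=\epsilon_p(f)\,\epsilon_p(g)\qquad(p=2,3).$$
This set has $k/24+O(1)$ elements. For $k\ge a+b$ the condition says that the triple product has its period on the Shimura curve of discriminant $6$; in particular the root number is $+1$.

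\begin{thm}\label{bounded}
There is a constant $c(f,g)$ such that
$$\#\{h\in\cH_k(f,g):\ L(\tfrac12,f\times g\times h)=0\}\le c(f,g)$$
for all even $k$ if $f\ne g$, and for all $k\equiv0\pmod4$ if $f=g$.
\end{thm}

The restriction for $f=g$ is necessary. Indeed, $L(s,f\times f\times h)=L(s,\Sym^2f\times h)L(s,h)$, and the last factor has root number $(-1)^{k/2}$. The same factorisation gives an application to $\mathrm{GL}(3)\times\mathrm{GL}(2)$.

\begin{cor}
For $k\equiv0\pmod 4$ one has $L(\frac12,\Sym^2f\times h)\,L(\frac12,h)\ne0$ for all but at most $c(f,f)$ forms $h\in\cH_k(f,f)$.
\end{cor}

Let us compare these statements with earlier work. In degree $2$ a positive proportion of non-vanishing in each large weight is due to Balkanova and Frolenkov \cite{BF}; for recent developments in level one see \cite{TB,Ji}. In degree $4$, H.\ Wang and X.\ Wang obtain a positive harmonic proportion in short intervals of weights \cite{WW}. In degree $6$, first moments give the existence of non-vanishing values (see e.g.\ \cite{Kh}). For triple products there are exact averages in the level aspect \cite{FW,Gu}. For instance, \cite{FW} obtains $\gg p^{3/4-\varepsilon}$ non-vanishing values in a family of size about $p^2$. For the families considered here we have not found even a positive proportion result in the literature.

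Our proof uses no moments. The Shimura curve is a quotient of the $3$-adic upper half plane. There the residues of all the brackets $[f,g]_n$ turn out to be integrals against a single invariant distribution, which we call a current. The currents of a given symmetry type form a module of rank one over a Hecke algebra in two variables, and in the situation of Theorem \ref{complete} the current of $f$ and $g$ generates this module. Our currents are $3$-adic counterparts of the Patterson--Sullivan distributions of Anantharaman and Zelditch \cite{AZ}. Power series in two Hecke operators appear in the work of Nicolas and Serre on modular forms modulo $2$ \cite{NS}.

Sections \ref{forms} and \ref{distr} collect what we need about modular forms and distributions, and reduce both theorems to a statement about brackets (Theorem \ref{span}). Currents are introduced in \S\ref{currents} and their Hecke module is studied in \S\ref{module}. Theorem \ref{bounded} is proved in \S\ref{proofbounded} and Theorem \ref{complete} in \S\ref{proofcomplete}. Some questions which remain open are listed in \S\ref{conclusion}.

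\section{Modular forms on the Shimura curve}\label{forms}

Let $R$ be the Hurwitz order in the quaternion algebra with basis $1,\qi,\qj,\qk$. Let $\theta\in\Z_3$ satisfy $\theta^2=-2$ and $\theta\equiv1\pmod3$. We identify $R\otimes\Z_3$ with $M_2(\Z_3)$ by
\begin{equation}\label{split}
\delta:=\qi-\qj=\theta\mat100{-1},\qquad w:=\qi+\qj=\theta\mat0110,\qquad \qk=\mat0{-1}10 .
\end{equation}
Put $\sigma=\qi+\qj+\qk$ and $\rho=1+\sigma$. In $\cG=\PGL_2(\Q_3)$ these two elements commute and have orders $2$ and $3$. On $\PP^1$ one has
$$\delta z=-z,\qquad wz=\frac1z,\qquad \sigma z=\frac\varpi z,\qquad \rho z=\frac{z+\theta-1}{(\theta+1)z+1},$$
where $\varpi=(\theta-1)/(\theta+1)$. We normalise the valuation by $v(3)=1$, so that $v(\varpi)=1$.

The image $\Gamma$ of $R[\frac16]^\times$ in $\cG$ is discrete and cocompact. Hence its subgroups of finite index are Zariski dense. Let $\Gamma^+$ be the subgroup of elements of square norm. Then $\Gamma/\Gamma^+\cong(\Z/2)^2$ is generated by $w$ and $\sigma$. Let $\Gamma_N$ be the stabiliser in $\Gamma$ of a point of $\PP^1(\Z/N)$, and put $\Gamma_N^+=\Gamma_N\cap\Gamma^+$.

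A \emph{ball} is a $\cG$-translate of $\Z_3\subset\PP^1(\Q_3)$. Balls correspond to oriented edges of the Bruhat--Tits tree. Put $U_0=3\Z_3$ and $U_\infty=wU_0=\qk U_0$. The elements $1,\qi,\qj,\qk$ carry $U_0$ to the four residue discs, and $\sigma U_0$ is the complement $U_0^c$. Therefore $\Gamma$ is transitive on balls.

Let $\cO$ be the ring of rigid analytic functions on $\Omega=\PP^1(\C_3)\setminus\PP^1(\Q_3)$. In even weight $k$ the group $\cG$ acts on $\cO$ by pushing forward $F(z)\,dz^{k/2}$. We fix an isomorphism $\C\cong\C_3$. The uniformisation theorem of \v Cerednik and Drinfeld \cite[Ch.~III]{BC} and the Jacquet--Langlands correspondence \cite{JL} give the following.

\begin{thm}\label{CD}
The Shimura curve of discriminant $6$ and Eichler level $N$ is isomorphic, as an orbifold, to $\Gamma_N^+\backslash\Omega$. The isomorphisms respect the projections between levels and the Hecke correspondences, and $\Gamma_N/\Gamma_N^+=\Gamma/\Gamma^+$ acts as the Atkin--Lehner group $\langle w_2,w_3\rangle$.

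A newform $f$ on $\Gamma_0(6N)$ corresponds to a form $F$ of the same weight on this curve, unique up to a scalar, with the same Hecke eigenvalues away from $6N$. Its traces to lower levels vanish, and it transforms under $\Gamma_N$ by the character $\chi_f$ with $\chi_f(w_p)=\epsilon_p(f)$. For $N=1$ these forms are a basis of the forms of each weight $k\ge2$.
\end{thm}

From now on $F$ and $G$ correspond to $f$ and $g$, and $\chi=\chi_f\chi_g$. Let $S_k(\chi)$ be the space of rigid forms of weight $k$ on which $\Gamma$ acts by $\chi$. It has a basis of Hecke eigenforms indexed by $\cH_k(f,g)$.

The Rankin--Cohen bracket of functions of positive weights $a$ and $b$ is
$$[F,G]_n=\sum_{r=0}^n(-1)^r\binom{n+a-1}{n-r}\binom{n+b-1}{r}F^{(r)}G^{(n-r)}.$$
It is covariant of weight $a+b+2n$ under all M\"obius transformations, and up to a scalar it is the only bidifferential operator with this property \cite{Co,Za}.

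\begin{lem}\label{same}
The identification of Theorem \ref{CD} carries the complex Rankin--Cohen brackets to the $3$-adic ones.
\end{lem}
\begin{proof}
For $N=1$ the quotient of the curve by $\langle w_2,w_3\rangle$ is a projective line with three elliptic points, of orders $e=2,4,6$. Let $J$ be a coordinate on it. For either uniformising variable $z$, the Schwarzian $\{z,J\}\,dJ^2$ is a rational quadratic differential. Its only poles are double poles at these points, with leading coefficients $\frac12(1-e^{-2})$. This determines it. Hence the formal expansions of the two variables at a general point differ by a M\"obius transformation, and the lemma follows from covariance.
\end{proof}

Next we make two Hecke operators explicit. For $\ell\nmid6$ the elements of $R$ of norm $\ell$ lie in $\ell+1$ cosets $\beta\Gamma$, and $T_\ell$ is the sum of representatives of norm $\ell$. These operators commute on the $\chi$-eigenspace of $\Gamma$ in any $\cG$-module. In the group ring of $\cG$ put
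\begin{equation}\label{hecke}
t_5=\sum_{\xi=\pm\qi,\pm\qj,\pm\qk}[1+3\xi],\qquad t_7=\sum_{\xi=\pm\qi\pm\qj\pm\qk}[1+3\xi],\qquad s=t_5-6,\qquad t=t_7-8-4s.
\end{equation}
The six elements in $t_5$ have norm $10$, and the eight in $t_7$ have norm $28$. They lie in the principal congruence subgroup of $\PGL_2(\Z_3)$. This group is compact and torsion-free, so it meets $\Gamma$ trivially, and the elements lie in distinct cosets. Thus $t_5$ and $t_7$ act on $\chi$-eigenspaces as $\chi(w)T_5$ and $T_7$.

Let $\Tr$ be the trace from $\Gamma_N^+$ to $\Gamma^+$. We shall prove

\begin{thm}\label{span}
Let $k=a+b+2n$, and assume that $4\mid k$ if $f=g$. Then the codimension of $\C[T_5,T_7]\Tr[F,G]_n$ in $S_k(\chi)$ is bounded independently of $n$. For the pair in Theorem \ref{complete} it is zero whenever $4\mid k$.
\end{thm}

This implies Theorems \ref{complete} and \ref{bounded}. Indeed, the number of eigenforms which do not occur in $\Tr[F,G]_n$ is at most the codimension. If $h$ does occur, then by Lemma \ref{same} the complex bracket has non-zero Petersson product with the transfer of $h$. The bracket is a linear combination of products of Maass--Shimura derivatives of $F$ and $G$. So the trilinear period on the three quaternionic automorphic representations is non-zero. By the theorem of Harris and Kudla \cite{HK}, the existence of such a non-zero period is equivalent to $L(\frac12,f\times g\times h)\ne0$. The finitely many weights $k<a+b$ only affect the constant $c(f,g)$.

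In what follows all spaces are taken over a finite extension $K$ of $\Q_3$ over which $F$ and $G$ are defined and which contains $\pi=3^{1/3}$. Its residue field is denoted by $\F$.

\section{Distributions}\label{distr}

By a distribution we mean a continuous functional on compactly supported locally analytic functions. We first recall how distributions describe forms on $\Omega$.

Let $\cP_{k-2}$ be the space of polynomials of degree at most $k-2$, with the action of weight $2-k$. A \emph{harmonic cocycle} of weight $k$ is a function $c$ from balls to $\cP_{k-2}^*$ such that $c(U^c)=-c(U)$ and such that the values on the four disjoint balls at any vertex have sum zero. Let $\Res_U$ be the residue on the annulus bounding $U$. For $U=\Z_3$ this is the coefficient of $dz/z$ on $1<|z|<3$.

\begin{thm}[Morita, Teitelbaum; see \cite{DT,Te}]\label{MT}
\ \\
(1) There is a $\cG$-equivariant bijection $u\mapsto\mu_u$ from $\cO$, in weight $2$, to the distributions of total mass zero on $\PP^1(\Q_3)$, with $u(z)=\int(z-x)^{-1}d\mu_u(x)$.\\
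(2) In weight $k$ put $c_u(U)(P)=\Res_U(Pu\,dz)$. The map $u\mapsto c_u$ is $\cG$-equivariant. For a subgroup of finite index in $\Gamma$ it is a bijection between invariant forms and invariant harmonic cocycles. For an invariant form of weight $2$, $\mu_u$ is the bounded measure $U\mapsto c_u(U)$.
\end{thm}

We identify a distribution $\mu$ on $\Z_3^d$ with its Amice transform
$$\int(1+X)^x\,d\mu(x)=\sum_nc_nX^n\qquad(n\text{ a multi-index}),$$
which converges on the open unit polydisc. For $\alpha>0$ put $v_\alpha(\mu)=\min_n(v(c_n)+\alpha|n|)$. In two variables we also use $v_{\alpha,\beta}$, which gives $X$ the weight $\alpha$ and $Y$ the weight $\beta$. Push-forward by a $\Z_3$-linear map does not decrease $v_\alpha$. In particular, rescaling a variable by a unit is an isometry.

We need two estimates. The second is of the type used in \cite[\S3]{LWX}. An estimate for an operator in one variable can be applied to either variable of a series in $X$ and $Y$, whatever the weight of the other.

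\begin{lem}\label{psi}
Let $0<\alpha\le\frac13$ and let $\mu$ be a distribution on $\Z_3$. Let $3_*\mu$ be its push-forward by $x\mapsto3x$, and let $\psi\mu$ be the push-forward of $\mu|_{3\Z_3}$ by $x\mapsto x/3$. Then
$$v_\alpha(3_*\mu)\ge v_{3\alpha}(\mu),\qquad v_{3\alpha}(\psi\mu)\ge v_\alpha(\mu)-2\alpha .$$
\end{lem}
\begin{proof}
The operator $3_*$ substitutes $Z=(1+X)^3-1$ for $X$, and $v_\alpha(Z-X^3)>3\alpha$. This gives the first inequality. It also shows that the $Z^nX^r$ with $0\le r\le2$ are an orthogonal basis for $v_\alpha$. The second inequality now follows from $\psi(Z^nX^r)=(-1)^rX^n$.
\end{proof}

\begin{lem}\label{perturb}
Let $0<\alpha\le\frac13$. Let $\phi:\Z_3^d\to\Z_3^d$ have components
$$\phi_i(x)=x_i+\sum_{|n|\ge1}c_{i,n}x^n,\qquad v(c_{i,n})\ge\max(1,|n|-1).$$
Then $v_\alpha(\phi_*\mu-\mu)\ge v_\alpha(\mu)+\alpha$ for every distribution $\mu$.
\end{lem}
\begin{proof}
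By continuity we may assume that the transform of $\mu$ is a polynomial. For a series $E=\sum c_{p,q}\binom xpX^q$ put
$$\omega(E)=\inf\,(v(c_{p,q})+\alpha|q|-\alpha|p|).$$
An integer-valued polynomial of degree $r$ is an integral combination of the $\binom xp$ with $|p|\le r$. Hence $\omega(EE')\ge\omega(E)+\omega(E')$. Moreover $\int\binom xp(1+X)^xd\mu=(1+X)^p\,\partial_X^p\mu/p!$, so that
\begin{equation}\label{omega}
v_\alpha\Big(\int E\,(1+X)^xd\mu\Big)\ge\omega(E)+v_\alpha(\mu).
\end{equation}
The transform of $\phi_*\mu$ is such an integral, with $E=\prod_{i,n}(1+X_i)^{c_{i,n}x^n}$. Induction on $v(c)$ shows that $Z=(1+X_i)^c-1$ satisfies $v_\alpha(Z)\ge\alpha(1+2v(c))$. For $c=c_{i,n}$ the $r$-th term of
$$(1+X_i)^{cx^n}-1=\sum_{r\ge1}\binom{x^n}rZ^r$$
therefore has
$$\omega\ge r\alpha\,(1+2v(c)-|n|)\ge r\alpha\max(1,|n|-1).$$
So the product converges and $\omega(E-1)\ge\alpha$. Now apply (\ref{omega}) to $E-1$.
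\end{proof}

\section{Rankin--Cohen brackets and currents}\label{currents}

\begin{df}
A current is a distribution on $\{(x,y)\in\PP^1(\Q_3)^2:x\ne y\}$. Let $\iota(x,y)=(y,x)$ and $\eta=\pm1$. A current $\mu$ has type $(\chi,\eta)$ if $\gamma\mu=\chi(\gamma)\mu$ for all $\gamma\in\Gamma$ and $\iota\mu=\eta\mu$.
\end{df}

Let $k=2j+2\ge4$. Polarisation gives a $\cG$-equivariant linear map $P\mapsto\kappa_P$ from $\cP_{k-2}$ to functions of $(x,y)$, such that
$$\kappa_P(x,y)=\Big(\frac{(cx+d)(cy+d)}{x-y}\Big)^j\qquad\text{for }P=(cz+d)^{2j}.$$
For a current $\mu$ define
$$\Phi_k(\mu)(U)(P)=\int_{U\times U^c}\kappa_P\,d\mu-\int_{U^c\times U}\kappa_P\,d\mu .$$
This is a harmonic cocycle, since in the sum over the four balls at a vertex all terms cancel in pairs. The map $\Phi_k$ is $\cG$-equivariant, and
\begin{equation}\label{flip}
\Phi_k(\iota\mu)=(-1)^{k/2}\,\Phi_k(\mu).
\end{equation}

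Let $H(x,y)$ belong to the algebraic tensor product $\cO\otimes\cO$, with weight $2$ in both variables. Theorem \ref{MT} attaches to $H$ a distribution on $\PP^1(\Q_3)^2$. We denote its restriction to $x\ne y$ by $\mu_H$. Let $D_k:\cO\otimes\cO\to\cO$ be the bracket $[\cdot,\cdot]_{j-1}$ in weights $(2,2)$, which has weight $k$.

This section consists of three lemmata. The first expresses the residues of a bracket by a current.

\begin{lem}\label{residue}
One has $c_{D_kH}=(-1)^{j-1}(j-1)!\binom{2j}{j-1}\,\Phi_k(\mu_H)$.
\end{lem}
\begin{proof}
Both sides are equivariant, and the translates of $P=1$ under the stabiliser of $\Z_3$ span $\cP_{k-2}$. So we may evaluate at $U=\Z_3$ and $P=1$, and take $H=u_1(x)u_2(y)$. Write $u_1=\sum a_nz^n$ and $u_2=\sum b_nz^n$ on $1<|z|<3$. Expanding the kernel $(z-x)^{-1}$ gives
$$\int_Ux^nd\mu_{u_1}=a_{-n-1},\qquad\int_{U^c}x^{-n-1}d\mu_{u_1}=-a_n\qquad(n\ge0),$$
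and similarly for $u_2$. Expand $\kappa_1=(x-y)^{-j}$ in powers of $x/y$ on $U\times U^c$, and in powers of $y/x$ on $U^c\times U$. The two integrals become
$$\sum_{p\le-1}\binom p{j-1}a_pb_{j-2-p}\qquad\text{and}\qquad-\sum_{p\ge j-1}\binom p{j-1}a_pb_{j-2-p}.$$
Their difference is $\Res_U(u_1^{(j-1)}u_2\,dz)/(j-1)!$. On the other hand, integration by parts and Vandermonde's identity give
$$\Res_U([u_1,u_2]_{j-1}dz)=(-1)^{j-1}\binom{2j}{j-1}\Res_U(u_1^{(j-1)}u_2\,dz).\qedhere$$
\end{proof}

To apply this to $F$ and $G$, put $l=(b-a)/2$ and
$$B_F(x,y)=(x-y)^{l-1}\,\partial_x^l\big((x-y)^{a+l-1}F(x)\big).$$
This is a polynomial in $y$ of degree at most $b-2$. For $F\ne0$ it vanishes along $y=x$ to order exactly $b-2-l$. By Bol's identity $\partial^l$ is covariant from weight $1-l$ to weight $1+l$. It follows that $F\otimes G\mapsto B_F(x,y)G(y)$ is covariant from weights $(a,b)$ to weights $(2,2)$. From now on let
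\begin{equation}\label{H}
H=\sum_{\gamma\in\Gamma^+/\Gamma_N^+}B_{\gamma F}(x,y)\,(\gamma G)(y),\qquad \mu^\eta=\mu_H+\eta\,\iota\mu_H .
\end{equation}
The current $\mu^\eta$ has type $(\chi,\eta)$. By the uniqueness of the bracket, $D_kH$ is a multiple of $\Tr[F,G]_n$ for $k=a+b+2n$. Thus Lemma \ref{residue} and (\ref{flip}) show that
\begin{equation}\label{multiple}
\Phi_k(\mu^\eta)\in K\cdot c_{\Tr[F,G]_n}.
\end{equation}

\begin{lem}\label{nonzero}
One has $\mu^+\ne0$. If $f\ne g$, then also $\mu^-\ne0$.
\end{lem}
\begin{proof}
Let $V_f$ and $V_g$ be spanned by the $\Gamma^+$-translates of $F$ and $G$. By strong approximation $\Gamma^+$ maps onto $\prod_{\ell\mid N}\mathrm{PSL}_2(\F_\ell)$; let $\Gamma'$ be the kernel. As $F$ and $G$ are new, both spaces are isomorphic to the tensor product of the Steinberg representations of these finite groups. This representation is irreducible and self-dual, and its $\Gamma_N^+$-invariants form a line. Hence $\Theta=\sum\gamma F\otimes\gamma G$ is non-zero. Also $V_f\cap V_g=0$ if $a=b$ and $f\ne g$.

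Since $\cP_{b-2}$ is absolutely irreducible under $\Gamma'$, multiplication $\cP_{b-2}\otimes V_g\to\cO$ is injective. Call its image $W$. It follows that $H$ is a non-zero element of $\cO\otimes W$. If $f=g$, then $H$ is symmetric, so $H+\iota H\ne0$.

Let $f\ne g$ and suppose that $H=\pm\iota H$. Then $H\in W\otimes\cO$. Choose a non-zero contraction $F_1\in V_f$ of $\Theta$. By the injectivity just noted, all coefficients of $B_{F_1}$, as a polynomial in $y$, are contractions of $H$ in the second variable. So they lie in $W$. Therefore $(x-y)^{b-2}\mapsto B_{F_1}(x,y)$ defines a $\Gamma'$-homomorphism $\cP_{b-2}\to W$. By Schur's lemma
$$B_{F_1}(x,y)=(x-y)^{b-2}G_1(x)\qquad\text{with }G_1\in V_g.$$
The order of vanishing along $y=x$ forces $l=0$. Then $F_1=G_1\in V_f\cap V_g$, a contradiction.

Thus $H+\eta\iota H\ne0$ in all the stated cases. It remains to see that its distribution $\lambda$ is not supported on the diagonal. If it were, its support would be a non-empty $\Gamma$-stable, hence infinite, subset of the diagonal. For any $r$ we could then choose $r$ disjoint balls, and functions $\varphi_i,\varphi_i'$ supported in the $i$-th ball, with $\lambda(\varphi_i\otimes\varphi_i')\ne0$. The matrix $(\lambda(\varphi_i\otimes\varphi'_{i'}))$ would be diagonal of rank $r$. This is impossible for large $r$, since $\lambda$ is a finite sum of products.
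\end{proof}

Let $C_k(\chi)\cong S_k(\chi)$ be the space of harmonic cocycles on which $\Gamma$ acts by $\chi$. The third lemma is an analogue of the theorem of Goldman and Millson on hyperbolic Poincar\'e series \cite{GM}.

\begin{lem}\label{onto}
For $\eta=(-1)^{k/2}$, the map $\Phi_k$ sends the currents of type $(\chi,\eta)$ onto $C_k(\chi)$.
\end{lem}
\begin{proof}
Let $\Gamma'\subset\Gamma^+$ be a torsion-free normal subgroup of finite index in $\Gamma$. By averaging and (\ref{flip}), it suffices to show that $\Gamma'$-invariant currents map onto $\Gamma'$-invariant harmonic cocycles. Write $\cP=\cP_{k-2}$. Such cocycles are the $1$-cycles on the finite quotient graph with coefficients in $\cP^*$. They form the space $H_1(\Gamma',\cP^*)$, which is dual to $H^1(\Gamma',\cP)$.

An element $\gamma\ne1$ of $\Gamma'$ is hyperbolic, with fixed points $z_\pm\in\PP^1(\Q_3)$. Only finitely many translates of its axis pass through a given edge. So the sum of the Dirac masses over the $\Gamma'$-orbit of $(z_+,z_-)$ is a current. Up to a non-zero factor, its image is the closed path of $\gamma$ with coefficient $P\mapsto\kappa_P(z_+,z_-)$. This functional is non-zero and $\gamma$-invariant, so its kernel is $(\gamma-1)\cP$.

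Let $u:\Gamma'\to\cP$ be a group cocycle orthogonal to all these cycles. Then $u(\gamma)\in(\gamma-1)\cP$ for all $\gamma$. Let $\mathbf H$ be the Zariski closure of $\{(u(\gamma),\gamma)\}$ in $\cP\rtimes\PGL_2$. It maps onto $\PGL_2$. It is a proper subgroup, because on it the augmented matrix $(\gamma-1\mid u)$ has rank less than $\dim\cP$. As $\cP$ is irreducible, $\mathbf H\cap\cP=0$. Hence $u$ extends to an algebraic cocycle of $\PGL_2$, which is a coboundary by complete reducibility.
\end{proof}

\section{The Hecke module of currents}\label{module}

Fix a type $(\chi,\eta)$ and put $\alpha=\frac13$. For a current $\mu$ of this type let $\hat\mu(X,Y)$ be its restriction to $U_0\times U_\infty$, and let $\nu(X,Y)$ be its restriction to $U_0\times U_0^c$. We regard both as distributions on $\Z_3^2$, through the parametrisations
$$(x,y)\mapsto(3x,w(3y))\qquad\text{and}\qquad(x,y)\mapsto(3x,\sigma(3y)),$$
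respectively. The symmetries $\delta$, $\iota w$ and $\iota\sigma$ show that $\hat\mu$ has parity $\chi(\delta)=\chi(w)$ under $(x,y)\mapsto(-x,-y)$, and that
\begin{equation}\label{sym}
\hat\mu(Y,X)=\eta\chi(w)\,\hat\mu(X,Y),\qquad\nu(Y,X)=\eta\chi(\sigma)\,\nu(X,Y).
\end{equation}
Since $w(3y)=\sigma(3\varpi y)$, the restriction of $\nu$ to $\Z_3\times3\Z_3$ is $(1\times\varpi)_*\hat\mu$. Since $\rho$ commutes with $\sigma$, it acts on both coordinates of $\nu$ by
\begin{equation}\label{rho}
x\mapsto\frac{x+x_0}{1+3(\theta+1)x},\qquad x_0=\frac{\theta-1}3\in\Z_3^\times .
\end{equation}
This map permutes the classes modulo $3$ cyclically, and $\chi(\rho)=1$. Hence
\begin{equation}\label{three}
\nu=(1+\rho+\rho^2)\,(1\times\varpi)_*\hat\mu .
\end{equation}
In particular $\hat\mu$ determines $\mu$.

Let $\cT=K\langle X/\pi,Y/\pi\rangle$ be the Tate algebra with valuation $v_\alpha$. We write its reduction as $\F[X,Y]$, where $X$ and $Y$ now stand for the classes of $X/\pi$ and $Y/\pi$. The \emph{symbol} of a non-zero element of $\cT$ is the reduction of a scalar multiple of valuation $0$. Put
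$$Q=XY,\qquad S=(X+Y)^2 .$$

\begin{lem}\label{symbols}
The operators $s/\pi^2$ and $t/\pi^4$ preserve the unit ball of $\cT$. On its reduction they act as multiplication by $-Q$ and $-QS$.
\end{lem}
\begin{proof}
Let $\xi=\left(\begin{smallmatrix}\xi_0&\xi_+\\ \xi_-&-\xi_0\end{smallmatrix}\right)$ be an integral pure quaternion. The element $1+3\xi$ preserves $U_0\times U_\infty$ and acts by
$$x\mapsto\frac{(1+3\xi_0)x+\xi_+}{1-3\xi_0+9\xi_-x},\qquad y\mapsto\frac{(1-3\xi_0)y+\xi_-}{1+3\xi_0+9\xi_+y}.$$
As a map of the five variables $(\xi,x,y)$, this is a map $\phi$ as in Lemma \ref{perturb} followed by the linear map $(\xi,x,y)\mapsto(x+\xi_+,y+\xi_-)$.

Regard a finite sum $\lambda=\sum\lambda_\xi[1+3\xi]$ as a measure in the variable $\xi\in\Z_3^3$. Let $\lambda'$ be its push-forward by $\xi\mapsto(\xi_+,\xi_-)$. For any distribution $m$ on $\Z_3^2$, Lemma \ref{perturb} applied to $\lambda\otimes m$ gives
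$$v_\alpha\big(\lambda m-\lambda'(X,Y)\,m(X,Y)\big)\ge v_\alpha(\lambda)+v_\alpha(m)+\alpha .$$
In particular $\lambda$ extends continuously to $\cT$.

Let $V_1,V_2,V_3$ be the Amice variables for the basis $\qi,\qj,\qk$, and put $u_i=V_i^2/(1+V_i)$. By (\ref{hecke}) the transforms of $t_5$ and $t_7$ are $\sum(2+u_i)$ and $\prod(2+u_i)$. So those of $s$ and $t$ are
$$u_1+u_2+u_3\qquad\text{and}\qquad2(u_1u_2+u_2u_3+u_3u_1)+u_1u_2u_3,$$
of valuations $2\alpha$ and $4\alpha$. By (\ref{split}), the pair $(\xi_+,\xi_-)$ equals $(\theta/2,\theta/2)$ for $\qi$ and $\qj$, and $(-1,1)$ for $\qk$. Thus the push-forwards of the $u_i/\pi^2$ reduce to $S$, $S$ and $(X-Y)^2=S-Q$. In characteristic $3$ we obtain $3S-Q=-Q$ and $2(3S^2-2QS)=-QS$.
\end{proof}

The next lemma shows that the symbols of currents lie in almost the same cone as the symbols of Hecke operators.

\begin{lem}\label{cone}
Let $\mu\ne0$ have type $(\chi,\eta)$. If $X^pY^q$ occurs in the symbol of $\hat\mu$, then $p\le3q+2$.
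\end{lem}
\begin{proof}
The map (\ref{rho}) is a map as in Lemma \ref{perturb} followed by a translation, and the translation multiplies the transform by $(1+X)^{x_0}$. Applying this in each variable, we see that $\rho-1$ increases $v_{\alpha,\alpha/3}$ by at least $\alpha/3$. So $1+\rho+\rho^2=(\rho-1)^2+3\rho$ increases it by at least $2\alpha/3$. By (\ref{three}) and Lemma \ref{psi},
$$v_{\alpha,\alpha/3}(\nu)\ge v_\alpha(\hat\mu)+2\alpha/3 .$$
Conversely, up to rescaling $y$ by a unit, $\hat\mu$ is obtained from $\nu$ by applying $\psi$ in the second variable. Lemma \ref{psi} and the symmetry (\ref{sym}) of $\nu$ now give
$$v_{\alpha/3,3\alpha}(\hat\mu)\ge v_{\alpha/3,\alpha}(\nu)-2\alpha=v_{\alpha,\alpha/3}(\nu)-2\alpha\ge v_\alpha(\hat\mu)-4\alpha/3 .$$
For a term $cX^pY^q$ of $\hat\mu$ with $v(c)+\alpha(p+q)=v_\alpha(\hat\mu)$, this implies $p/3+3q\ge p+q-4/3$, which is the assertion.
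\end{proof}

Let $\cN$ be the closure in $\cT$ of the space of all $\hat\mu$ with $\mu$ of type $(\chi,\eta)$. The operators $s$ and $t$ commute on $\cN$. By Lemma \ref{symbols} they make it a module over the Tate algebra in two variables
$$A=K\langle s/\pi^2,\,t/\pi^4\rangle .$$
The polynomials with the parity and symmetry of $\hat\mu$ form the space $e\cdot\F[Q,S]$, where $e$ is one of $1$, $X+Y$, $X-Y$, $X^2-Y^2$, according to the type.

\begin{prop}\label{rankone}
The $A$-module $\cN$ is finitely generated, and $\cN/Am$ is a torsion module for every non-zero $m\in\cN$. If $e\ne1$ and the symbol of $m$ is a constant multiple of $e$, then $\cN=Am$.
\end{prop}
\begin{proof}
Let $\cN^\circ$ and $A^\circ$ be the unit balls, and let $\bar\cN\subset\F[X,Y]$ be the reduction of $\cN^\circ$. The non-zero elements of $\bar\cN$ are symbols of currents. By Lemma \ref{symbols} the reduction of $A^\circ$ acts on them as the polynomial ring $\bar A=\F[Q,QS]$.

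Write an element of $\bar\cN$ as $e\sum c_{q,r}Q^qS^r$. Among its terms of a given total degree take the one with $r$ maximal. Then the monomial $X^{q+2r+\deg e}Y^q$ occurs, and Lemma \ref{cone} gives $2r+\deg e\le2q+2$. The other terms of this degree have smaller $r$ and larger $q$. So all terms satisfy $r\le q+1$, and even $r\le q$ if $e\ne1$. In other words,
$$\bar\cN\subset Q^{-1}e\bar A,\qquad\text{and}\qquad\bar\cN\subset e\bar A\quad\text{if }e\ne1 .$$
Thus $\bar\cN$ is finitely generated over $\bar A$, of rank at most one. As $\cN^\circ$ and $A^\circ$ are complete, lifts of generators of $\bar\cN$ generate $\cN^\circ$. This proves the first and the last assertion.

For the second, scale $m$ to have valuation $0$. The reduction of the finitely generated module $\cN^\circ/A^\circ m$ is then torsion over $\bar A$. By Nakayama's lemma, this module vanishes after localisation at the prime of $A^\circ$ generated by a uniformiser of $K$. So it is a torsion module.
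\end{proof}

Finally let $\eta=(-1)^{k/2}$. Then
$$\Phi_k(\mu)(U_0)(P)=2\int_{U_0\times U_\infty}\kappa_{(1+\rho+\rho^2)P}\,d\mu .$$
In our coordinates every $\kappa_P$ is a polynomial in $3x$ and $3y$ divided by $(1-9xy)^j$. Moreover
$$v\Big(\int(3x)^p(3y)^q\,d\hat\mu\Big)\ge v_\alpha(\hat\mu)+(1-\alpha)(p+q).$$
An element of $C_k(\chi)$ is determined by its value at $U_0$. Hence $\Phi_k$ extends to a continuous map
\begin{equation}\label{Phi}
\Phi_k:\cN\to C_k(\chi).
\end{equation}
It commutes with $s$ and $t$, and it is surjective by Lemma \ref{onto}. Since the target is finite dimensional, $\Phi_k(Am)=K[T_5,T_7]\,\Phi_k(m)$ for all $m\in\cN$.

\section{A proof of Theorem \ref{bounded} using the Casimir operator}\label{proofbounded}

We have to prove the first assertion of Theorem \ref{span}. Fix $\eta$, with $\eta=1$ if $f=g$, and consider the weights $k=2j+2$ with $(-1)^{k/2}=\eta$. Let $m\in\cN$ correspond to the current $\mu^\eta$ of (\ref{H}). It is non-zero by Lemma \ref{nonzero}.

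The weights are separated by the Casimir operator $(x-y)^2\partial_x\partial_y$ on $\PP^1\times\PP^1$, which commutes with $\cG$ and $\iota$. It multiplies $(x-y)^{-j}$, and hence every $\kappa_P$, by $c_k=-j(j+1)$. Let $\Delta$ be its transpose, acting on currents. Then $\Phi_k\circ\Delta=c_k\Phi_k$.

In the coordinates of $\hat\mu$ the Casimir operator is $-\frac19(1-9xy)^2\partial_x\partial_y$. On Amice transforms, the transpose of $\partial_x$ is multiplication by $\log(1+X)$, and the transpose of multiplication by $x$ is $(1+X)\partial_X$. Both are bounded on $\cT$. So $\Delta$ extends to a continuous $A$-linear endomorphism of $\cN$.

Put $M=\cN/A[\Delta]m$. By (\ref{multiple}) and (\ref{Phi}), the codimension in Theorem \ref{span} is at most
$$\dim_K M/(\Delta-c_k)M .$$
By Proposition \ref{rankone}, $M$ is a finitely generated module over an affinoid algebra of dimension at most one. By Noether normalisation it is finitely generated over a Tate algebra $K\langle z\rangle$ in one variable, whose action commutes with $\Delta$. This ring is a principal ideal domain. Its torsion submodule $M_0\subset M$ is therefore finite dimensional, and $M/M_0$ is free. Put
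$$d_c(z)=\det(c-\Delta\mid M/M_0)\in K\langle z\rangle .$$
This is a monic polynomial in $c$, so $d_c=0$ for only finitely many $c$. For all other $c$,
$$\dim_KM/(\Delta-c)M\le\dim_KM_0+\dim_KK\langle z\rangle/(d_c).$$
By Weierstrass preparation, the last term is the degree of the reduction of a scalar multiple of $d_c$ of norm one. All the $d_c$ lie in one finite dimensional subspace of $K\langle z\rangle$. The reduction of the unit ball of this subspace is a finite dimensional space of polynomials, so these degrees are bounded.

The numbers $c_k$ are distinct. Hence only finitely many weights have been left out, and for these we use the bound $\dim S_k(\chi)$. This proves the first assertion of Theorem \ref{span}, and with it Theorem \ref{bounded}.\qed

\section{A proof of Theorem \ref{complete} by a computation modulo 3}\label{proofcomplete}

Let $a=b=2$. Then $H=\sum\gamma F\otimes\gamma G$, and by Theorem \ref{MT} the current $\mu^\eta$ is a bounded measure.

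\begin{prop}\label{criterion}
Suppose that $\chi(w)=-1$, that $c_F$ and $c_G$ take integral values in $K$, and that $\mu^\eta\big((3+9\Z_3)\times U_\infty\big)$ is a unit. Then, for all $k=4+2n$ with $(-1)^{k/2}=\eta$, the form $\Tr[F,G]_n$ generates $S_k(\chi)$ under $T_5$ and $T_7$. Consequently $L(\frac12,f\times g\times h)\ne0$ for all $h\in\cH_k(f,g)$.
\end{prop}
\begin{proof}
Let $m\in\cN$ correspond to $\mu^\eta$. It has integral coefficients and is odd under $(x,y)\mapsto(-x,-y)$, so its constant term vanishes. The coefficient of $X$ is
$$\int x\,dm\equiv2\,\mu^\eta\big((3+9\Z_3)\times U_\infty\big)\pmod3,$$
which is a unit. Thus the symbol of $m$ is a non-zero linear form, and so it is a multiple of $e=X\pm Y$. Proposition \ref{rankone} gives $\cN=Am$. Now apply (\ref{multiple}) and (\ref{Phi}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
Take $N=11$ and $\eta=1$. The pairs $(a_2,a_3)$ for $66a$ and $66b$ are $(-1,1)$ and $(1,-1)$ \cite{Cr}. So $\chi_f$ and $\chi_g$ are distinct and non-trivial, and $\cH_k(f,g)$ is the set of forms in the theorem.

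We identify $R/11R$ with $M_2(\F_{11})$ by (\ref{split}), with $\theta$ replaced by $3$. On $\PP^1(\F_{11})$ we then have
$$\delta z=-z,\qquad\qk z=-\frac1z,\qquad\sigma z=\frac6z,\qquad\rho z=\frac{z+2}{4z+1}.$$
The orbits of $\rho$ are
$$O_0=\{0,\pm2\},\quad O_\infty=\{\infty,\pm3\},\quad O_1=\{1,4,5\},\quad O_{-1}=\{-1,-4,-5\}.$$
The element $\delta$ fixes the first two orbits and interchanges the last two. The element $\sigma$ interchanges both pairs.

Let $\Gamma_{11}$ be the stabiliser of $0$. For a ball $U$ define a function $C_f(U)$ on $\PP^1(\F_{11})$ by $C_f(U)(\gamma0)=c_{\gamma F}(U)$ for $\gamma\in\Gamma^+$, and define $C_g$ in the same way. Then
$$C_f(\gamma U)=\chi_f(\gamma)\,\gamma C_f(U)\quad(\gamma\in\Gamma),\qquad\mu_H(U\times U')=\langle C_f(U),C_g(U')\rangle,$$
where $\langle\cdot,\cdot\rangle$ is the sum of the products over the twelve points. The non-zero function $\varphi=C_f(U_0)$ satisfies
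$$\rho\varphi=\varphi,\qquad\delta\varphi=\chi_f(\delta)\varphi,\qquad\sigma\varphi=-\chi_f(\sigma)\varphi .$$
Harmonicity gives $\varphi(0)+\varphi(\infty)+\varphi(1)+\varphi(-1)=0$, since these four points form the orbit of $0$ under $1,\qi,\qj,\qk$. Up to scalars the solutions are as follows.
$$\begin{array}{c|rrrr|cc}
&O_0&O_\infty&O_1&O_{-1}&\text{character at }\delta&\text{character at }\sigma\\\hline
\varphi_1&1&-1&0&0&+1&+1\\
\varphi_2&0&0&1&-1&-1&+1\\
\varphi_3&1&1&-1&-1&+1&-1
\end{array}$$
Hence, after scaling, $f$ and $g$ correspond to $\varphi_2$ and $\varphi_3$ in some order. In particular $c_F$ and $c_G$ are integral, and $\chi(w)=\chi(\delta)=-1$.

The ball $B=\rho\sigma\qk U_0=\rho(9\Z_3)$ is one of the two balls $\pm3+9\Z_3$. Let $\tau=\qk^{-1}\rho\sigma\qk$. On $\PP^1(\F_{11})$ it acts by $\tau z=(3z+4)/(2z+3)$, and $\tau^{-1}z=-\tau(-z)$. Since $\varphi_2$ is odd and $\varphi_3$ is even, we obtain
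$$\mu^+(B\times U_\infty)=\langle\tau\varphi_2,\varphi_3\rangle-\langle\tau\varphi_3,\varphi_2\rangle=2\sum_z\varphi_2(z)\,\varphi_3(\tau z).$$
Now $\tau$ maps $1,4,5$ to $-3,\infty,4$, and it maps $-1,-4,-5$ to $1,-5,0$. Therefore
$$\mu^+(B\times U_\infty)=2\big((1+1-1)-(-1-1+1)\big)=4 .$$
As $\mu^+$ is odd under $\delta$, the quantity in Proposition \ref{criterion} is $\pm4$, a $3$-adic unit. This proves the second assertion of Theorem \ref{span}, and Theorem \ref{complete}.
\end{proof}

\section{Concluding remarks and open questions}\label{Conclusion}\label{conclusion}

\begin{enumerate}
\item For a given pair of forms of weight $2$, the hypothesis of Proposition \ref{criterion} is a finite computation on $\PP^1(\Z/N)$. Is it satisfied by infinitely many pairs?

\item Our proof gives no explicit value for $c(f,g)$. Nor does it decide whether the total number of exceptions, summed over all the weights in Theorem \ref{bounded}, is always finite.

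\item For $k\ge a+b$ the root number is also $+1$ if $\epsilon_p(h)=-\epsilon_p(f)\epsilon_p(g)$ for both $p=2$ and $p=3$. The period then lives on a modular curve, which has no $3$-adic uniformisation of the kind used here. These forms $h$, and triples of level one, are not covered by our results.

\item The constructions of \S\ref{currents} make sense for any prime dividing the discriminant of a Shimura curve. The discriminant $6$ is used above all in \S\ref{module}, where a current is described by a single power series. For other curves the Hecke algebra may have several components. Is the current of $f$ and $g$ non-zero on each component allowed by its type?
\end{enumerate}

\end{document}
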